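\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Miss}{\operatorname{Miss}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tH}{\widetilde H}
\newcommand{\tB}{\widetilde B}

\title[Deterministic Counting of Edge Colorings]{Deterministic Approximate Counting\\ of Edge Colorings Near Vizing's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a deterministic polynomial-time algorithm for approximately counting proper edge colorings with an asymptotically optimal number of colors.
On every simple $n$-vertex graph of maximum degree $\Delta$, it achieves relative error $\epsilon$ in $(n/\epsilon)^{O(1)}$ time whenever
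$q\ge\Delta+C(\Delta^{5/6}L^{1/6}+L)$, where $L=\log(2n/\epsilon)$.
Both $C$ and the exponent are absolute constants.
In particular, $(1+o(1))\Delta$ colors suffice for inverse-polynomial error when $\Delta=\omega(\log n)$.
Earlier algorithms for general graphs needed about $2\Delta$ colors with randomness.
Deterministic ones needed about $3\Delta$ colors at bounded degree and about $4\Delta$ at unbounded degree.

We derive a recursion for conditional marginals that follows Kempe chains, and control its truncation by a counting form of Vizing's fan argument.
We evaluate a damped version of the recursion with the compression method of Yin and Zhang, and remove the damping by analytic extrapolation.
\end{abstract}

\maketitle

\section{Introduction}

By Vizing's theorem~\cite{Viz64}, the edges of a simple graph of maximum degree $\Delta$ can be properly colored with $\Delta+1$ colors.
Counting edge colorings exactly is \#P-hard~\cite{CGW16}, and algorithms for approximate counting have needed far more colors than Vizing's theorem does.
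Markov chain methods reached $(10/3+o(1))\Delta$ colors~\cite{ALO21}, then $(2+o(1))\Delta$~\cite{WZZ24}, and recently $2\Delta+O(1)$~\cite{Haq26} and $2\Delta$~\cite{Miz26}.
Deterministically, Chen, Wang, Zhang and Zhang~\cite{CWZZ25} reached $3\Delta$ colors, with a running-time exponent that grows with $\Delta$.
Yin and Zhang~\cite{YZ26} showed how to remove the degree from such exponents.
Their algorithm for vertex colorings, run on the line graph, needs about $4\Delta$ colors.

These results treat edge colorings as vertex colorings of a line graph, whose degree can be $2\Delta-2$.
They all lie in the greedy range $q\ge2\Delta-1$, where every proper partial coloring extends to a full one.
With fewer colors, a partial coloring can leave an edge with no available color, so arguments that must hold under every pinning break down.
Whether the range below $2\Delta$ is tractable at all, even with randomness, has been raised as an open problem; see~\cite{DKLP25}.
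We study the following form of it:
\begin{quote}
\emph{Can edge colorings be approximately counted, in deterministic polynomial time, with nearly as few colors as are needed to find one?}
\end{quote}

The answer is yes once the maximum degree exceeds the logarithm of the number of vertices by a growing factor.
Write $Z_q(G)$ for the number of proper edge colorings of $G$ with colors in $[q]$.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic algorithm with the following guarantee.
Let $G$ be a simple graph with $n\ge2$ vertices and maximum degree $\Delta$, let $\epsilon\in(0,1)$, and put $L=\log(2n/\epsilon)$.
For every integer
\[
    q\ge\Delta+C\bigl(\Delta^{5/6}L^{1/6}+L\bigr),
\]
the algorithm approximates $Z_q(G)$ to relative error $\epsilon$ in $(n/\epsilon)^{O(1)}$ time, with an absolute exponent.
\end{theorem}

Thus, for every fixed $\gamma>0$, it suffices to have $(1+\gamma)\Delta+O_\gamma(\log(n/\epsilon))$ colors.
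If $\Delta=\omega(\log n)$ and $\epsilon\ge n^{-O(1)}$, then $(1+o(1))\Delta$ colors suffice, and the leading constant cannot be lowered.
No assumption is made on girth, codegrees, expansion or regularity.

Theorem~\ref{thm:main} follows from a bound on the error per edge, whose hypothesis does not involve $n$.

\begin{theorem}\label{thm:edge}
There is an absolute constant $C_0$ such that the following holds.
Let $G$ be a simple graph with $n$ vertices, $m$ edges and maximum degree at most $\Delta<q$.
Put $\delta=1-\Delta/q$, and let $\xi\in(0,1/2)$ satisfy
\begin{equation}\label{eq:hyp}
    \delta^6q\ge C_0\log(q/\xi).
\end{equation}
Then a deterministic algorithm computes $\widehat Z$ with $|\log\widehat Z-\log Z_q(G)|\le\xi m$ in $\poly(n,q,\xi^{-1})$ time.
\end{theorem}

These theorems fall short of an FPTAS in one respect: the accuracy is limited by the number of colors.
For fixed $\delta$ and a fixed large $q$, the error per edge can be made $e^{-\Omega_\delta(q)}$, but not arbitrarily small.
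We do not know how to remove this restriction.

\begin{remark*}[Computation model]
All computations are exact over the rationals.
For rational $\epsilon$ and $\xi$, the stated bounds hold for bit operations, up to a factor polynomial in the length of the numerical input.
\end{remark*}

\subsection{Technical Overview}
Counting reduces to estimating the probability that an edge has a given color, conditional on the colors of a few \emph{pinned} edges.
We compare that color with one that no pinned edge uses.
Exchanging the two colors along the Kempe chain of the edge is a bijection, except when the chain contains a pinned edge.
We compute the probability of this obstruction by following the chain and pinning its edges one at a time.
Each step asks for another conditional marginal, so we obtain a closed recursion (Section~\ref{sec:recursion}).

Two features make this recursion useful below $2\Delta$.
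A Kempe chain in an edge coloring does not branch, so it has at most $\Delta$ possible next edges, each with probability about $1/q$.
Also, if $K$ edges are pinned, then at most $2K$ of these next edges lead to a pinned edge.
Obstructions are therefore rare while $K$ is small compared with $q$, and we truncate the recursion at such a depth.
To justify the truncation, we need bounds on the true marginals that do not come from the recursion.
They follow from a double-counting argument with Vizing fans (Lemma~\ref{lem:insert}).

The truncated recursion can have superpolynomial size.
The compression method of~\cite{YZ26} applies when the messages are sums of product functions of small total coefficient weight.
Our bound on obstructions holds pointwise and does not control this weight.
We therefore multiply each obstruction probability by a parameter $z$.
For $0\le z\le c\delta^3$ the weights stay bounded and compression applies (Section~\ref{sec:oracle}).
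The pointwise bound shows that the output is holomorphic for $|z|\le4/\delta$.
The two scales are polynomially related, so extrapolating to $z=1$ costs only an absolute power of the accuracy (Section~\ref{sec:extrapolation}).

\subsection{Related Work}
The algorithm of~\cite{CWZZ25} rests on coupling independence~\cite{CFGZZ25}, which also gives zero-freeness~\cite{SS26}.
Fewer colors are known to suffice on special graphs: on trees, Glauber dynamics mixes in polynomial time with $\Delta+1$ colors~\cite{DHP20}.
Edge colorings of complete bipartite graphs include Latin rectangles, whose asymptotic enumeration is a separate line of work~\cite{GM90,Lat26}.
A logarithmic degree hypothesis like ours appears in the theorem of Hayes and Vigoda on vertex colorings of graphs of large girth~\cite{HV03}.

Several of our tools come from earlier work.
Truncated recursions for marginals go back to Weitz~\cite{Wei06}, with versions for matchings~\cite{BGKNT07} and colorings~\cite{GK07}.
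Liebenau and Wormald~\cite{LW24} use contracting recursions for edge probabilities in asymptotic enumeration.
Kempe exchanges are a standard tool for sampling colorings~\cite{WSK89,Vig00}.
Lemma~\ref{lem:insert} counts Vizing's recolorings~\cite{Viz64}, and its conclusion is a ratio bound of the kind used by Rosenfeld~\cite{Ros20}.
From Yin and Zhang~\cite{YZ26} we take the representation of messages by sums of products, their compression under a random walk on the recursion, and the use of an auxiliary parameter followed by interpolation.
Their compression step is a greedy form of Maurey's sampling argument~\cite{Pis81}.
Our contribution is the Kempe-chain recursion and its analysis below the greedy range.

\subsection*{AI Disclosure}
The arguments and the text of this paper were produced by an AI system.

\section{A Kempe-chain recursion}\label{sec:recursion}

In this section and the next, $G=(V,E)$ is a simple graph of maximum degree at most $\Delta=(1-\delta)q$.
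We fix an integer $K$ and two auxiliary parameters satisfying
\begin{equation}\label{eq:K}
    2\le K\le10^{-5}\delta^4q,\qquad \theta=\frac{\delta}{20},\qquad \kappa=\frac{6K}{\delta q}.
\end{equation}

A \emph{pin} is a pair $(e,c)$ of an edge and a color.
A \emph{pinning of depth $k$}, where $1\le k\le K$, is a sequence $\tau$ of $k$ pins with colors in $[k]$.
It is \emph{proper} if its edges are distinct and adjacent edges have different colors.
Write $\tau+(e,c)$ for the result of appending a pin.
We use two indicators:
\begin{itemize}
\item $I_\tau(e,c)=1$ if $e$ is not pinned and no edge adjacent to $e$ is pinned to $c$;
\item $J_\tau(w,a)=1$ if some edge at the vertex $w$ is pinned to $a$.
\end{itemize}

The following lemma, proved in Appendix~\ref{app:insert}, supplies our bounds on the true distribution.

\begin{lemma}\label{lem:insert}
Let $\Gamma$ be a simple graph of maximum degree at most $\Delta$.
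Let $t>0$, and let $Q$ be an integer with $Q\ge\Delta+t$ and $t^2\ge4Q$.
Then every edge $e$ of $\Gamma$ satisfies
\[
    Z_Q(\Gamma-e)\le\frac{10Q}{t^2}\,Z_Q(\Gamma).
\]
In particular, $Z_Q(\Gamma)>0$.
\end{lemma}

By~\eqref{eq:K}, the lemma applies with $Q=q-k$ and $t=\delta q/2$ for every $k\le K$.
Hence every proper pinning $\tau$ of depth $k$ extends to $G$: color the other edges with $k+1,\ldots,q$.
Let $\mu_\tau$ be the uniform distribution on the proper $q$-edge-colorings $\sigma$ extending $\tau$, and put
\[
    p_\tau(e,a)=I_\tau(e,a)\,\mu_\tau\bigl(\sigma(e)=a\bigr).
\]
This is the conditional marginal when $e$ is unpinned, and zero when $e$ is pinned.

\subsection{Outline}
Let $\tau$ be proper of depth $k<K$.
For distinct $c,b\in[k+1]$ with $I_\tau(e,c)=1$, draw $\sigma$ from $\mu_{\tau+(e,c)}$.
The \emph{Kempe chain} of $e$ is its component in the subgraph of edges colored $c$ or $b$.
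It is a path or a cycle.
Let $B_\tau(e;c,b)$ be the probability that it contains an edge pinned by $\tau$.

Now take $c\in[k]$ with $I_\tau(e,c)=1$, and take $b=k+1$.
Exchanging $c$ and $b$ on the chain is a bijection between the extensions of $\tau$ with $\sigma(e)=c$ and those with $\sigma(e)=b$, when both are restricted to chains that avoid $\tau$.
Therefore
\begin{equation}\label{eq:kempe}
    p_\tau(e,c)\bigl(1-B_\tau(e;c,b)\bigr)=p_\tau(e,b)\bigl(1-B_\tau(e;b,c)\bigr).
\end{equation}
The colors above $k$ are interchangeable, so every unpinned edge $e$ also satisfies
\begin{equation}\label{eq:normal}
    (q-k)\,p_\tau(e,k+1)+\sum_{c=1}^kp_\tau(e,c)=1.
\end{equation}

We next express $B$ through marginals.
An \emph{end} is a triple $\alpha=(w,a,b)$ of a vertex and two distinct colors.
At depth $k$ we use ends with colors in $[k]$.
Let $\omega$ be a second end, with vertex $u$.
Given $\sigma$ extending $\tau$, the \emph{walk from $\alpha$ against $\omega$} applies the first of these rules that fits.
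\begin{enumerate}
\item If an edge of color $a$ at $w$ is pinned, the walk succeeds.
\item If $w$ has no edge of color $a$, or that edge leads to $u$, the walk fails.
\item Otherwise it pins that edge $ww'$ and continues from the end $(w',b,a)$.
\end{enumerate}
Let $H^1_\tau(\alpha,\omega)$ be the probability of success under $\mu_\tau$.
After a success, we may keep the new pins and run a second walk from $\omega$ against the final end of the first walk.
Let $H^2_\tau(\alpha,\omega)$ be the probability that both walks succeed, and put $H^0=1$.
Conditioning on the first step gives, for $j\in\{1,2\}$ and depth $k<K$,
\begin{equation}\label{eq:walk}
    H^j_\tau(\alpha,\omega)=J_\tau(w,a)H^{j-1}_\tau(\omega,\alpha)
    +\sum_{w'\in N(w)\setminus\{u\}}p_\tau(ww',a)\,H^j_{\tau+(ww',a)}\bigl((w',b,a),\omega\bigr).
\end{equation}
Terms with $I_\tau(ww',a)=0$ are omitted.
In particular, the sum is empty when $J_\tau(w,a)=1$.

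For $e=uv$, write $\tau'=\tau+(e,c)$, $\alpha_u=(u,b,c)$ and $\alpha_v=(v,b,c)$.
Then
\begin{equation}\label{eq:block}
    B_\tau(e;c,b)=H^1_{\tau'}(\alpha_v,\alpha_u)+H^1_{\tau'}(\alpha_u,\alpha_v)-H^2_{\tau'}(\alpha_v,\alpha_u).
\end{equation}
Indeed, the walk from $\alpha_v$ follows the chain away from $e$ through $v$.
It can return to the part already explored only at $u$, where it fails.
So it succeeds exactly when it meets an edge of $\tau$ in this direction, and the same is true of the walk from $\alpha_u$.
After the first walk succeeds, the second cannot reach the new pins without first meeting an edge of $\tau$.
Thus $H^2$ is the probability of meeting $\tau$ in both directions, and~\eqref{eq:block} is inclusion--exclusion.

We now truncate these identities at depth $K$ and insert the damping parameter $z$.
For a pinning $\tau$ of depth $k<K$ and $a,c\in[k]$, define
\begin{align}
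    R_\tau(e,c)&=I_\tau(e,c)\,\frac{1-z\tB_\tau(e;k+1,c)}{1-z\tB_\tau(e;c,k+1)},\label{eq:R}\\
    Y_\tau(e,a)&=\frac{R_\tau(e,a)}{1-F_\tau(e)},\qquad
    F_\tau(e)=\frac1q\sum_{c=1}^k\bigl(1-R_\tau(e,c)\bigr).\label{eq:Y}
\end{align}
At depth $K$, set $Y_\tau=0$.
At every depth, put $\tH^0=1$ and
\begin{equation}\label{eq:H}
    \tH^j_\tau(\alpha,\omega)=J_\tau(w,a)\tH^{j-1}_\tau(\omega,\alpha)
    +\frac1q\sum_{w'\in N(w)\setminus\{u\}}Y_\tau(ww',a)\,\tH^j_{\tau+(ww',a)}\bigl((w',b,a),\omega\bigr),
\end{equation}
where the sum is omitted at depth $K$.
Finally, $\tB$ is obtained from $\tH$ by formula~\eqref{eq:block}.

These quantities are defined in decreasing order of depth, and in the order $R,Y,\tH^1,\tH^2$ within a depth.
When $I_\tau(e,c)=0$ we have $R_\tau(e,c)=Y_\tau(e,c)=0$.
So the values at proper pinnings depend only on values at proper pinnings.
At $z=1$, the number $Y_\tau(e,a)/q$ is our approximation to $p_\tau(e,a)$.

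\subsection{Analysis}
We first show that the recursion is bounded on a large disk.
We will use the following consequences of~\eqref{eq:K}:
\begin{equation}\label{eq:arith}
    \frac{1+\theta}{1-\theta}\le2,\qquad \frac{3K}{q}\le\theta,\qquad
    \frac{1+\theta}{(1-\theta)^2}\le1+\frac\delta2,\qquad
    \frac{\Delta}{q}\Bigl(1+\frac\delta2\Bigr)\le1-\frac\delta2.
\end{equation}

\begin{lemma}\label{lem:disk}
At every proper pinning $\tau$, the quantities in~\eqref{eq:R}--\eqref{eq:H} are rational functions of $z$ with no pole in $|z|\le4/\delta$.
On this disk, $|Y_\tau|\le1+\delta/2$ and $|\tH^j_\tau|\le1$.
Moreover, if $j\in\{1,2\}$ and $\alpha=(w,a,b)$ has $J_\tau(w,a)=0$, then $|\tH^j_\tau(\alpha,\omega)|\le\kappa$.
\end{lemma}
\begin{proof}
We use backward induction on the depth $k$.
The claims are immediate at $k=K$.

Let $k<K$ and $I_\tau(e,c)=1$.
No edge of $\tau$ at an endpoint of $e$ has color $c$ or $k+1$.
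Hence all six $\tH$ terms that enter~\eqref{eq:R} start from an end with $J=0$.
Both $\tB$ terms are then at most $3\kappa$ in modulus, and
\[
    |z\tB|\le\frac{12\kappa}{\delta}=\frac{72K}{\delta^2q}\le\theta.
\]
It follows that $|R_\tau|\le(1+\theta)/(1-\theta)$.
By~\eqref{eq:arith}, we get $|F_\tau|\le\theta$ and $|Y_\tau|\le1+\delta/2$.

Suppose $J_\tau(w,a)=0$.
At most $2K$ vertices $w'$ lie on an edge pinned to $b$.
Their $\tH$ factors in~\eqref{eq:H} have modulus at most $1$, and the other factors have modulus at most $\kappa$.
Thus
\[
    |\tH^j_\tau(\alpha,\omega)|\le\frac{1+\delta/2}{q}\,(2K+\Delta\kappa)
    \le\frac{3K}{q}+\Bigl(1-\frac\delta2\Bigr)\kappa=\kappa\le1.
\]
If $J_\tau(w,a)=1$, then $\tH^j_\tau(\alpha,\omega)=\tH^{j-1}_\tau(\omega,\alpha)$, which has modulus at most $1$ by induction on $j$.
\end{proof}

The next lemma concerns the true distribution.
It shows that a walk stops with probability $\Omega(\delta^2)$ at every step.

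\begin{lemma}\label{lem:stop}
Let $\tau$ be proper of depth $k$, let $a\in[k]$, and let $w\in V$.
Then
\[
    \max_{e\ni w}p_\tau(e,a)\le\frac{40}{\delta^2q},
    \qquad
    \sum_{e\ni w}p_\tau(e,a)\le1-\frac{\delta^2}{41}.
\]
\end{lemma}
\begin{proof}
All these terms vanish if $J_\tau(w,a)=1$, so assume $J_\tau(w,a)=0$.
Put $\lambda=40/(\delta^2q)$, and let $x$ be the probability under $\mu_\tau$ that no edge at $w$ has color $a$.

Group the extensions of $\tau$ by their first $k$ color classes $(M_1,\ldots,M_k)$.
These are edge-disjoint matchings containing the pins, and each such tuple has $Z_{q-k}(G-\bigcup_iM_i)$ extensions.
Fix an unpinned edge $e\ni w$.
Deleting $e$ from $M_a$ maps the tuples with $e\in M_a$ injectively to tuples in which $M_a$ misses $w$.
By Lemma~\ref{lem:insert} with $Q=q-k$ and $t=\delta q/2$, the old tuple has at most $\lambda$ times as many extensions as the new one.
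Hence $p_\tau(e,a)\le\lambda x\le\lambda$.
Summing over $e$ gives $1-x\le\lambda\Delta x\le40x/\delta^2$, so $x\ge\delta^2/41$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
At $z=1$, every pinning $\tau$ of depth $1$ and every edge $e$ satisfy
\[
    \Bigl|p_\tau(e,1)-\frac{Y_\tau(e,1)}q\Bigr|\le8\Bigl(1-\frac{\delta^2}{82}\Bigr)^{K-2}.
\]
\end{lemma}
\begin{proof}
For $2\le k\le K$, let $D_k$ be the maximum of $|H^j_\tau(\alpha,\omega)-\tH^j_\tau(\alpha,\omega)|$ over proper pinnings of depth $k$, all ends, and all $j$.
At depth $K$ both terms lie in $[0,1]$, so $D_K\le1$.

We first show that, for proper $\tau$ of depth $k<K$ and $a\in[k]$,
\begin{equation}\label{eq:marg-error}
    \Bigl|p_\tau(e,a)-\frac{Y_\tau(e,a)}q\Bigr|\le4D_{k+1}\Bigl(p_\tau(e,a)+\frac4q\Bigr).
\end{equation}
The left side is zero if $e$ is pinned.
Otherwise write $p_c=p_\tau(e,c)$ and $b=k+1$, and put $r_c=p_c-R_\tau(e,c)p_b$ for $c\in[k]$.
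If $I_\tau(e,c)=0$, then $r_c=0$.
If $I_\tau(e,c)=1$, replace each $B$ in~\eqref{eq:kempe} by $\tB$.
By~\eqref{eq:block}, each changes by at most $3D_{k+1}$.
Dividing by $1-\tB_\tau(e;c,b)\ge1-3\kappa\ge3/4$ gives
\[
    |r_c|\le4D_{k+1}(p_c+p_b).
\]
Let $r=\sum_{c\le k}r_c$.
Since $k\le q-k$, equation~\eqref{eq:normal} gives $|r|\le4D_{k+1}$.
The same equation can be written as $q(1-F_\tau(e))p_b=1-r$.
Consequently,
\[
    p_a=\frac{Y_\tau(e,a)}q\,(1-r)+r_a .
\]
Both $|Y_\tau(e,a)|/q$ and $p_b$ are at most $2/q$, which proves~\eqref{eq:marg-error}.

Now let $2\le k<K$, and subtract~\eqref{eq:H} from~\eqref{eq:walk} at an end with $J_\tau(w,a)=0$.
Write each summand of the difference as $p\,(H-\tH)+(p-Y/q)\tH$.
By Lemma~\ref{lem:stop}, the first parts contribute at most $(1-\delta^2/41)D_{k+1}$.
In the second parts, Lemma~\ref{lem:disk} gives $|\tH|\le\kappa$, except for at most $2K$ summands where $|\tH|\le1$.
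By~\eqref{eq:marg-error} and Lemma~\ref{lem:stop}, their total is at most
\[
    4D_{k+1}\Bigl(2K\cdot\frac{44}{\delta^2q}+5\kappa\Bigr)
    \le\frac{472K}{\delta^2q}\,D_{k+1}\le\frac{\delta^2}{82}\,D_{k+1}.
\]
At an end with $J_\tau(w,a)=1$, the error equals an error at the same depth with $j$ reduced by one.
There is no error at $j=0$.
Therefore $D_k\le(1-\delta^2/82)D_{k+1}$.
Iterating this bound and applying~\eqref{eq:marg-error} at $k=1$ proves the lemma.
\end{proof}

\section{Evaluating the damped recursion}\label{sec:oracle}

\begin{proposition}\label{prop:oracle}
Assume~\eqref{eq:K} and put $\rho=2^{-15}\delta^3$.
Given a pinning $\tau_0$ of depth $1$, an edge $e_0$, a number $z\in[0,\rho]$ and $\eta\in(0,1)$, a deterministic algorithm computes $Y_{\tau_0}(e_0,1)$ to additive error $\eta$ in $\poly(n,q,\eta^{-1})$ time.
\end{proposition}

\subsection{Outline}
We regard each quantity in the recursion as a function of the pinning, which may now be improper.
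For a set $S\subseteq E\times[K]$ of pins, let $\chi_S(\tau)$ indicate that no pin of $\tau$ belongs to $S$.
A \emph{list} is an expression $\sum_ia_i\chi_{S_i}$, and its \emph{weight} is $\sum_i|a_i|$.
The weight bounds the absolute value of the function.

Since $\chi_S\chi_{S'}=\chi_{S\cup S'}$, lists can be multiplied, and weight is submultiplicative.
Substituting $\tau+(e,c)$ for $\tau$ deletes some terms and keeps the rest.
The indicator $I_\tau(e,c)$ has the form $\chi_S$, of weight $1$.
The indicator $J_\tau(w,a)$ has the form $\chi_\varnothing-\chi_S$, of weight $2$.

We keep the lists short with the following special case of the compression routine of Yin and Zhang.

\begin{lemma}[{\cite[Proposition~4]{YZ26}}]\label{lem:compress}
Let $\nu$ be a nonnegative measure of total mass at most $1$ on pinnings, with an oracle for the integrals $\int\chi_S\,d\nu$.
Given a list $U$ of weight at most $W$ and an integer $M\ge1$, one can deterministically compute a list $\widehat U$ of at most $M$ terms, each with coefficient $\pm W/M$, such that
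\[
    \|\widehat U-U\|_{L^2(\nu)}\le W/\sqrt M .
\]
The number of operations and oracle calls is polynomial in $M$ and the description length of $U$.
\end{lemma}

The cited statement is for probability measures.
The version above follows by normalizing $\nu$, the case $\nu=0$ being trivial.
Note that $\widehat U$ again has weight at most $W$.

\subsection{Algorithm and analysis}
\begin{proof}[Proof of Proposition~\ref{prop:oracle}]
A \emph{cell} is one of the functions $\tau\mapsto R_\tau(e,c)$, $\tau\mapsto Y_\tau(e,a)$ or $\tau\mapsto\tH^j_\tau(\alpha,\omega)$ with $j\in\{1,2\}$, where the depth and all other arguments are fixed.
There are $N=O(n^2K^5)$ cells.
The \emph{root} is the cell $Y(e_0,1)$ at depth $1$.

For each occurrence of a cell on the right side of~\eqref{eq:R}--\eqref{eq:H}, after expanding $\tB$ and $F$, draw an arc to it from the cell on the left.
If the occurrence appends a pin to $\tau$, label the arc with that pin.
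This gives an acyclic multigraph.
Put $A=8/\delta$ and assign the following probabilities to the arcs.
\begin{itemize}
\item From $R(e,c)$: probability $1/8$ for each of its six $\tH$ terms.
\item From $Y(e,a)$: probability $1/2$ for the numerator, and $1/(2q)$ for each $R$ term of $F$.
\item From $\tH^j$: probability $(1+\delta/2)/q$ for each $\tH^j$ term, $1/(Aq)$ for each $Y$ term, and $1/A$ for the $\tH^{j-1}$ term when $j=2$.
\end{itemize}
By~\eqref{eq:arith}, the probabilities leaving any cell sum to at most $1$.

Start a random walk at the root with the pinning $\tau_0$.
It follows arcs with these probabilities, appends their labels, and stops with the remaining probability.
Let $\nu_X(\tau)$ be the probability that it reaches the cell $X$ with pinning $\tau$.
The walk visits each cell at most once, so $\nu_X$ has mass at most $1$.
The integral $\int\chi_S\,d\nu_X$ is $\chi_S(\tau_0)$ times the total probability of the paths from the root to $X$ that have no label in $S$.
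One pass through the acyclic graph computes it.

\emph{The algorithm.}
We process the cells in the order in which they were defined.
For each cell $X$ we store a list $\widehat X$ of at most $M$ terms, with weight at most
\begin{equation}\label{eq:weights}
    \frac{1+\theta}{1-\theta}\ \text{ for }R,\qquad
    1+\frac\delta2\ \text{ for }Y,\qquad
    \Bigl(\frac4\delta\Bigr)^j\ \text{ for }\tH^j .
\end{equation}
To obtain $\widehat X$, we substitute the stored lists into the formula for $X$ and expand the sums and products.
We then apply Lemma~\ref{lem:compress} under $\nu_X$, with $W$ equal to the bound in~\eqref{eq:weights}.

The formulas for $R$ and $Y$ each contain one reciprocal $1/(1-U)$.
We check below that the list $U$ has weight at most $\theta$.
We replace the reciprocal by $T_\ell$, where $\ell=\lceil\log_2M\rceil$ and
\[
    T_0=1,\qquad T_{i+1}=1+\mathcal C(UT_i).
\]
Here $\mathcal C$ denotes compression under $\nu_X$ with $W=\theta/(1-\theta)$.
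By induction, each $T_i$ has weight at most $1/(1-\theta)$.
Each step multiplies the $L^2(\nu_X)$ distance from $1/(1-U)$ by at most $\theta$ and adds at most $M^{-1/2}$.
The final distance is therefore at most $3M^{-1/2}$.

\emph{Weights.}
Suppose the lists stored so far satisfy~\eqref{eq:weights}.
Each $\tB$ then has weight at most $8/\delta+16/\delta^2\le24/\delta^2$, so $z\tB$ has weight at most $\theta$.
This gives the bound for $R$.
The list for $F$ has weight at most $3K/q\le\theta$, and~\eqref{eq:arith} gives the bound for $Y$.
Before compression, the list for $\tH^j$ has weight at most
\[
    2\Bigl(\frac4\delta\Bigr)^{j-1}+\Bigl(1-\frac\delta2\Bigr)\Bigl(\frac4\delta\Bigr)^j=\Bigl(\frac4\delta\Bigr)^j .
\]
So all the compressions are valid.
The same induction works with absolute values in place of weights.
It shows that the exact recursion is defined on all pinnings and obeys~\eqref{eq:weights} pointwise, with $|z\tB|,|F|\le\theta$.

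\emph{Errors.}
Let $X^\circ$ be the exact formula for $X$ applied to the stored lists.
The factor multiplying a reciprocal is bounded by $2$, and the last compression has $W\le16/\delta^2$.
Hence
\begin{equation}\label{eq:local}
    \|\widehat X-X^\circ\|_{L^2(\nu_X)}\le22\,\delta^{-2}M^{-1/2}.
\end{equation}
Write $d(X)=|\widehat X-X|$.
The pointwise bounds give the following inequalities, in which each term is evaluated at the pinning where it occurs in the recursion:
\begin{align*}
    |R^\circ-R|&\le2z\sum_{\text{six terms}}d(\tH),\\
    |Y^\circ-Y|&\le2\,d\bigl(R(e,a)\bigr)+\frac2q\sum_{c\le k}d\bigl(R(e,c)\bigr),\\
    |(\tH^j)^\circ-\tH^j|&\le d(\tH^{j-1})+\frac1q\sum_{w'}\Bigl[\Bigl(1+\frac\delta2\Bigr)d(\tH^j)+\Bigl(\frac4\delta\Bigr)^jd(Y)\Bigr].
\end{align*}
Give the cells the scales $s_R=4A$, $s_Y=A$ and $s_{\tH^j}=A^{-j}$.
Since $8A^3z\le1/8$, the three inequalities imply
\[
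    s_X\,d(X)(\tau)\le s_X\,|\widehat X-X^\circ|(\tau)+\sum_{X\to X'}P(X\to X')\,s_{X'}\,d(X')(\tau').
\]
The sum is over the arcs leaving $X$, the number $P(X\to X')$ is the arc probability, and $\tau'$ is $\tau$ with the arc label appended, if there is one.
Unrolling this inequality from the root and using Cauchy--Schwarz with~\eqref{eq:local}, we obtain
\[
    A\,\bigl|\widehat Y_{\tau_0}(e_0,1)-Y_{\tau_0}(e_0,1)\bigr|
    \le\sum_Xs_X\int|\widehat X-X^\circ|\,d\nu_X
    \le88AN\delta^{-2}M^{-1/2}.
\]
Thus $M=\lceil(88N/(\delta^2\eta))^2\rceil$ suffices.
Every intermediate list has size polynomial in $n$, $K$ and $M$.
Since $K\le q$ and $\delta^{-1}\le q$, the running time is $\poly(n,q,\eta^{-1})$.
\end{proof}

\begin{remark*}[Bit implementation]
No rounding is needed for rational $z$.
Every compressed list has coefficients $\pm W/M$, where $W$ is one of five fixed rationals, so bit lengths do not accumulate from cell to cell.
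The integrals are sums over paths of length $O(K)$ whose arc probabilities have a common denominator of polynomial size.
They can therefore be computed and compared exactly in polynomial time.
\end{remark*}

\section{Analytic Extrapolation}\label{sec:extrapolation}

It remains to pass from $z\in[0,\rho]$ to $z=1$.
We use the standard error estimate for Lagrange interpolation, in the following form.

\begin{lemma}[{\cite[Lemma~15]{YZ26}}]\label{lem:lagrange}
Let $0<\rho<1<r$, and let $\phi$ be holomorphic on a neighborhood of the disk $|z|\le r$ with $|\phi|\le\Lambda$ on that disk.
Let $d\ge1$, and let $P$ be the polynomial of degree at most $d$ that interpolates estimates of $\phi(i\rho/d)$, $0\le i\le d$, each with error at most $\eta$.
Then
\[
    |P(1)-\phi(1)|\le\frac{\Lambda}{r-1}\,r^{-d}+\Bigl(\frac{2\mathrm e}{\rho}\Bigr)^d\eta .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
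Put
\[
    \zeta=\frac{\xi}{2q^2},\qquad K=2+\bigl\lceil82\,\delta^{-2}\log(16/\zeta)\bigr\rceil .
\]
For a sufficiently large $C_0$, hypothesis~\eqref{eq:hyp} implies~\eqref{eq:K}.

We first estimate $p_{(f,1)}(g,1)$ to additive error $\zeta$, for any edges $f,g$ of any subgraph of $G$.
Let $\phi(z)=Y_{(f,1)}(g,1)$ and $r=4/\delta\ge4$.
By Lemma~\ref{lem:cutoff}, the number $\phi(1)/q$ is within $\zeta/2$ of the desired value.
By Lemma~\ref{lem:disk}, we may apply Lemma~\ref{lem:lagrange} with $\Lambda=2$ and $\rho=2^{-15}\delta^3$.
Observe that $2\mathrm e/\rho\le r^9$.

Take the least $d\ge1$ with $r^{-d}\le\zeta/4$, and obtain the samples from Proposition~\ref{prop:oracle} with $\eta=r^{-10d}$.
The interpolation error is at most $2r^{-d}\le\zeta/2$, as required.
Moreover,
\[
    \eta^{-1}\le(4r/\zeta)^{10}\le(16q/\zeta)^{10},
\]
so the cost is $\poly(n,q,\xi^{-1})$ with an absolute exponent.

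Now build $G$ from the empty graph by adding one edge at a time.
Suppose the edge $uv$ is added to the subgraph $\Gamma$.
The ratio $Z_q(\Gamma+uv)/Z_q(\Gamma)$ is the expected number of colors missing at both $u$ and $v$ in a uniform coloring of $\Gamma$.
By color symmetry and inclusion--exclusion,
\[
    \frac{Z_q(\Gamma+uv)}{Z_q(\Gamma)}
    =q-\deg_\Gamma(u)-\deg_\Gamma(v)+\sum_{f\ni u}\ \sum_{g\ni v}p_{(f,1)}(g,1).
\]
Here the edges and marginals are those of $\Gamma$, and $f\ne g$ because $G$ is simple.
There are at most $q^2$ terms, so we estimate the ratio to additive error $\xi/2$.
Lemma~\ref{lem:insert} with $Q=q$ and $t=\delta q$ shows that the ratio is at least $\delta^2q/10\ge1$.
Its logarithm is therefore estimated to within $\xi$.
We return the product of the $m$ estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are at most $n^3/2$ pairs of adjacent edges.
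If $q\ge n^3/\epsilon$, a union bound gives $Z_q(G)\ge(1-\epsilon/2)q^{|E|}$, and we output $q^{|E|}$.

Otherwise set $\xi=\epsilon/n^2$, so that $\log(q/\xi)\le5L$.
If $q\ge2\Delta$, then $\delta\ge1/2$ and $\delta^6q\ge CL/64$.
If $q<2\Delta$, then
\[
    \delta^6q=\frac{(q-\Delta)^6}{q^5}\ge\frac{C^6\Delta^5L}{(2\Delta)^5}=\frac{C^6L}{32}.
\]
In both cases~\eqref{eq:hyp} holds for a sufficiently large $C$.
Theorem~\ref{thm:edge} then estimates $\log Z_q(G)$ to within $\xi|E|\le\epsilon/2$, which gives relative error at most $\epsilon$.
The running time is $(n/\epsilon)^{O(1)}$ because $q<n^3/\epsilon$.
\end{proof}

\appendix
\section{Inserting an edge}\label{app:insert}

\begin{proof}[Proof of Lemma~\ref{lem:insert}]
Let $e=uv$ and $Z=Z_Q(\Gamma)$.
Write $\Miss_\sigma(w)$ for the set of colors absent at $w$ in a coloring $\sigma$, and put $m_w=Q-\deg_\Gamma(w)\ge t$.

A coloring $\sigma$ of $\Gamma-e$ has $|\Miss_\sigma(u)\cap\Miss_\sigma(v)|$ extensions to $\Gamma$.
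So at most $2Z/t$ colorings have $t/2$ or more extensions.
Let $\Omega$ be the set of the remaining colorings of $\Gamma-e$.

\emph{Recoloring along a fan.}
Fix $\sigma\in\Omega$.
At least $t/2$ colors are missing at $v$ and present at $u$.
Hence $u$ has at least $t/2$ neighbors $w\ne v$ with $\sigma(uw)\in\Miss_\sigma(v)$.
Consider the triples $(w,a,b)$ in which $w$ is such a neighbor, $a\in\Miss_\sigma(u)$ and $b\in\Miss_\sigma(w)$.
Give each triple mass $1/m_w$.
Since $|\Miss_\sigma(w)|=m_w$, the total mass is at least $|\Miss_\sigma(u)|\,t/2$.

Call a triple \emph{bad} if $a\ne b$ and a path with colors $a,b$ joins $u$ to $w$, and \emph{good} otherwise.
In a bad triple, $u$ and $w$ are the two endpoints of their $\{a,b\}$-component, because each misses one of the two colors.
Thus each pair $(a,b)$ lies in at most one bad triple.
The good triples therefore have total mass at least
\begin{equation}\label{eq:good}
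    |\Miss_\sigma(u)|\Bigl(\frac t2-\frac Qt\Bigr)\ge\frac{t^2}{4}.
\end{equation}

For a good triple, put $c=\sigma(uw)$, and note that $c\notin\{a,b\}$.
Exchange $a$ and $b$ on the $\{a,b\}$-component of $w$, doing nothing if $a=b$.
Now $a$ is missing at both $u$ and $w$, and $c$ is still missing at $v$.
Recolor $uw$ with $a$ and color $uv$ with $c$.
The result is a proper coloring $\sigma'$ of $\Gamma$ with $\sigma'(uv)\in\Miss_{\sigma'}(w)$.
The data $(\sigma',w,b)$ determine $a=\sigma'(uw)$, and reversing the steps then recovers $\sigma$.

For a coloring $\sigma'$ of $\Gamma$, define
\[
    \Phi_c(\sigma')=\sum_{w\in N_\Gamma(u)}\frac{\mathbf 1\{c\in\Miss_{\sigma'}(w)\}}{m_w}.
\]
There are $Q$ choices for $b$, so the injection above and~\eqref{eq:good} give
\begin{equation}\label{eq:double}
    \frac{t^2}{4}\,|\Omega|\le Q\sum_{\sigma'}\Phi_{\sigma'(uv)}(\sigma').
\end{equation}

\emph{Averaging over colors.}
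Fix distinct colors $c,c'$.
On the colorings with $\sigma'(uv)=c$, exchange $c$ and $c'$ on every $\{c,c'\}$-component except the one containing $uv$.
This is an involution $\sigma'\mapsto\sigma''$.
A vertex outside the excepted component misses $c$ in $\sigma'$ exactly when it misses $c'$ in $\sigma''$.
At most two vertices of that component miss $c$.
Hence $\Phi_c(\sigma')\le\Phi_{c'}(\sigma'')+2/t$, and so
\[
    \sum_{\sigma':\,\sigma'(uv)=c}\Phi_c(\sigma')\le\sum_{\sigma':\,\sigma'(uv)=c}\Bigl(\Phi_{c'}(\sigma')+\frac2t\Bigr).
\]
This also holds for $c'=c$.
Average it over $c'\in[Q]$, using $\sum_{c'}\Phi_{c'}(\sigma')=\deg_\Gamma(u)\le Q$ and $t\ge2$, and then sum over $c$.
The sum on the right of~\eqref{eq:double} is thus at most $2Z$.
Since $t\le Q$, we conclude that
\[
    Z_Q(\Gamma-e)\le\frac{2Z}{t}+\frac{8QZ}{t^2}\le\frac{10Q}{t^2}\,Z .
\]
Positivity follows by induction on the number of edges.
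\end{proof}

\end{document}
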